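\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{QueB}{Question B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\OS}{\mathcal{O}_{\mathcal{S}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\oV}{\overline{V}}

\begin{document}
\title[Mod $p$ homology growth of $\mathcal{S}$-arithmetic groups]{Mod $p$ homology growth of $\mathcal{S}$-arithmetic groups in positive characteristic}
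\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a global field of characteristic $p>0$, and let $\Gamma$ be an $\mathcal{S}$-arithmetic subgroup of a simply connected absolutely almost simple $k$-group, acting on a building of dimension $d$. We prove that the mod $p$ Betti numbers of the principal congruence subgroups of $\Gamma$ grow sublinearly in the index in every degree below $d$, with an explicit rate. The group may be of any type, and cocompact or not. In degree $d$, the Betti number relative to the cusps is asymptotic to the absolute value of the Euler--Poincar\'e characteristic. Thus L\"uck approximation holds for these families in the defining characteristic. The proof rests on an analogue of Garland's vanishing theorem for algebraic representations in characteristic $p$. For $\mathrm{SL}_2$, an arbitrary set $\mathcal{S}$ and generic coefficients of odd weights, it also shows that the homology modulo the cusp stabilizers is concentrated in degree $\#\mathcal{S}$, where it is given by Serre's formula.\\
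\textbf{MSC codes:} primary 11F75, 20J05, 20G30; secondary 20E42, 22E40.\\
\textbf{Keywords:} arithmetic groups, function fields, Bruhat--Tits buildings, homology growth, relative homology, vanishing theorems.
\end{abstract}
\maketitle

\section{Introduction}\label{sec intro}

Let $\mathtt{G}$ be a simple group of rank $d$ over a non-archimedean local field. Its lattices act properly on the Bruhat--Tits building \cite{BT}, a contractible complex of dimension $d$, and much of what is known about their homology comes from this action. With rational coefficients the picture is simple. Garland \cite{Garland} and Casselman \cite{Casselman} proved that a cocompact lattice has no homology in degrees $0<i<d$, so that the remaining Betti number can be read from the Euler characteristic. Their proofs use the positivity of a Laplacian or the theory of unitary representations. Neither is available for coefficients of positive characteristic.

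Over function fields, the study of non-cocompact lattices along these lines begins with Serre \cite{SerreCohomology,SerreTrees}. Harder \cite{Harder77} extended the rational vanishing theorem to this setting. Finiteness properties were determined by Stuhler \cite{Stuhler} for $\SL_2$, and by Bux, K\"ohl and Witzel \cite{BKW} in general.

Let $k$ be a global function field with field of constants $\mathbb{F}$ of characteristic $p$. Let $\cS$ be a set of $s\geq1$ places of $k$, and let $\OS$ be the ring of $\cS$-integers. Let $\bG\subseteq\SL_n$ be a simply connected absolutely almost simple $k$-group, and put $\Gamma=\bG(k)\cap\SL_n(\OS)$. This group acts on the product $X$ of the buildings of the groups $\bG(k_v)$, $v\in\cS$. We assume that
\[
d=\dim X=\sum_{v\in\cS}\mathrm{rk}_{k_v}\bG
\]
is positive. For a subgroup $G\subseteq\Gamma$ of finite index, the Euler--Poincar\'e characteristic is
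\[
\chi(G)=\sum_{\tau\in G\backslash X}\frac{(-1)^{\dim\tau}}{\#G_\tau}=[\Gamma:G]\,\chi(\Gamma).
\]
It is non-zero and has sign $(-1)^d$ \cite[\S3]{SerreCohomology}.

Let $X_\infty$ be the subcomplex of cells with non-trivial stabilizer in $G$. For a $G$-module $M$ we consider the relative homology
\[
H_i(G\bmod X_\infty,M)=H_i\big(C_\bullet(X,X_\infty)\otimes_GM\big).
\]
If $G$ is torsion-free, this is the ordinary homology of $G$. If $\bG=\SL_2$ and the torsion of $G$ is $p$-primary, it is the homology $H_i(G\bmod G_\sigma,M)$ of $G$ modulo its cusp stabilizers \cite[Lemma~6.3]{AB}. See \cite{BV} for the relation between $X_\infty$ and the Tits building of $\mathrm{GL}_n(k)$ when $s=1$. For a tree, these groups are completely known.

\begin{ThmA}[{\cite[Ch.~II, \S2.9]{SerreTrees}}]
Assume that $\bG=\SL_2$, that $s=1$ and that the torsion of $G$ is $p$-primary. Let $M$ be a finite-dimensional representation of $G$ over any field. Then $H_i(G\bmod G_\sigma,M)$ vanishes for $i\neq1$, and has dimension $|\chi(G)|\dim M$ for $i=1$.
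\end{ThmA}

Alvarado and Bravo \cite{AB} recently studied $\SL_2$ for arbitrary $s$. They prove that the alternating sum of the dimensions of the relative homology groups is $\chi(G)\dim M$. They point out that this does not determine the individual groups, and they ask whether the homology is concentrated in a single degree \cite[Rem.~6.6]{AB}.

For trivial coefficients in $\Fp$, exact vanishing below degree $d$ cannot be expected. For a non-zero proper ideal $I\subset\OS$, let $\Gamma(I)$ be the kernel of $\Gamma\to\SL_n(\OS/I)$, and put $|I|=\#(\OS/I)$. The group $\Gamma(I)$ is residually a finite $p$-group, so $H_1(\Gamma(I),\Fp)\neq0$. The natural question is therefore asymptotic.

\begin{QueB}
Does $\dim H_i(\Gamma(I),\Fp)/[\Gamma:\Gamma(I)]$ tend to $0$ for every $i<d$, as $|I|\to\infty$? Is the relative homology asymptotically concentrated in degree $d$?
\end{QueB}

Over $\mathbb{Q}$, limits of this kind are $\ell^2$-Betti numbers, by L\"uck's approximation theorem \cite{Luck94}. Question B is an instance of the approximation problem in positive characteristic \cite{Farber,Luck16}. There is no general theorem to appeal to. Indeed, Avramidi, Okun and Schreve \cite{AOS} showed that rational and mod $p$ growth can differ for groups acting geometrically on CAT(0) complexes.

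For lattices of higher rank, the known results are of two kinds. The first kind concerns degree one. Sublinear growth was proved by Ab\'ert, Gelander and Nikolov \cite{AGN} for right-angled lattices, by Fr\k{a}czyk \cite{Fraczyk} modulo $2$ for locally symmetric spaces, and by Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} for real Lie groups and products of trees. See \cite{Slutsky} for the torsion in degree one. The second kind uses the cusps. Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} treat, over $\mathbb{Q}$, the degrees below the rational rank. Their method needs infinite unipotent subgroups, so it does not apply to cocompact lattices, and for $\SL_2$ the rational rank is $1$. We know of no earlier result that reaches all degrees below $d$ for a cocompact irreducible lattice with $d\geq3$, or for $\SL_2(\OS)$ with $s\geq3$.

In this article we answer Question B for every $\bG$ and every $\cS$.

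\section{Main results}\label{sec main}

Throughout, $C$ denotes a positive constant that depends only on $\cS$ and on the $k$-group $\bG\subseteq\SL_n$. Its value may change from line to line.

\begin{theorem}\label{thm growth}
Let $I\subset\OS$ be a non-zero ideal with $|I|\geq16$, and let $G$ be any subgroup of finite index in $\Gamma(I)$. Then, for every $i<d$,
\[
\dim H_i(G,\Fp)\leq C\,[\Gamma:G]\,\frac{\log\log|I|}{\log|I|}.
\]
The factor $\log\log|I|$ can be omitted if $\bG=\SL_n$, or if $\bG$ is the norm one group of a central simple algebra in its regular representation.
\end{theorem}

The group $G$ need not be normal, nor a congruence subgroup, and the congruence subgroup property is not used. The second result determines each relative Betti number to leading order.

\begin{theorem}\label{thm relative}
Under the same hypotheses, put $\beta_i=0$ for $i<d$ and $\beta_d=|\chi(\Gamma)|$. Then, for $0\leq i\leq d$,
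\[
\left|\frac{\dim H_i(G\bmod X_\infty,\Fp)}{[\Gamma:G]}-\beta_i\right|\leq C\,\frac{\log\log|I|}{\log|I|}.
\]
The factor $\log\log|I|$ can be omitted in the same cases as above.
\end{theorem}

The numbers $\beta_i$ are the $\ell^2$-Betti numbers of $\Gamma$. By arithmeticity, Theorem \ref{thm growth} has the following consequence for arbitrary lattices of higher rank.

\begin{corollary}\label{cor lattices}
Let $\Lambda$ be a finitely generated irreducible lattice in a finite product of isotropic absolutely almost simple groups over local fields of characteristic $p$, of total rank $d\geq2$. For every $\epsilon>0$ there is a subgroup $\Lambda_0$ of finite index such that
\[
\dim H_i(\Lambda',\Fp)\leq\epsilon\,[\Lambda:\Lambda']
\]
for every $i<d$ and every subgroup $\Lambda'$ of finite index in $\Lambda_0$.
\end{corollary}

These statements concern trivial coefficients, but we deduce them from a study of algebraic coefficients. For those there is an exact analogue of Garland's theorem. Weights and roots are taken with respect to a maximal split torus.

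\begin{theorem}\label{thm vanishing}
Let $\mathbf{H}$ be a simply connected semisimple group of rank $d\geq1$ over a local field $K$ of characteristic $p$, and let $\Lambda\subset\mathbf{H}(K)$ be a cocompact lattice. Let $W$ be an algebraic representation of $\mathbf{H}$ over $K$, none of whose weights lies in the real span of fewer than $d$ roots. Then
\[
H_i(\Lambda,W)=H^i(\Lambda,W)=0\qquad\text{for all } i<d.
\]
\end{theorem}

The same method extends Theorem A to every $s$. Let $\mathbb{K}$ be the fraction field of $k\otimes_{\mathbb{F}}\cdots\otimes_{\mathbb{F}}k$, with one factor for each $v\in\cS$. Given integers $n_v\geq0$, put
\[
M_{(n_v)}=\bigotimes_{v\in\cS}\mathrm{Sym}^{n_v}(\mathbb{K}^2).
\]
The group $\SL_2(k)$ acts on the factor of index $v$ through the embedding $k\to\mathbb{K}$ of index $v$.

\begin{theorem}\label{thm SL2}
Let $G$ be an $\cS$-arithmetic subgroup of $\SL_2(k)$ whose torsion is $p$-primary, and let $M=M_{(n_v)}$ with every $n_v$ odd. Then $H_i(G\bmod G_\sigma,M)$ vanishes for $i\neq s$, and
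\[
\dim_{\mathbb{K}}H_s(G\bmod G_\sigma,M)=|\chi(G)|\prod_{v\in\cS}(n_v+1).
\]
\end{theorem}

Remark 6.6 of \cite{AB} raises the possibility of concentration in degree $1$ for all coefficients of finite rank. Theorems \ref{thm relative} and \ref{thm SL2} show that this fails for $s\geq2$, and that the relevant degree is $s$.

The proof of Theorem \ref{thm growth} has two steps. First, each point of $X$ defines a norm on an algebraic representation $V$, and the boundary maps of the chain complex do not increase norms. If the weights of $V$ are in general position, the reduction of this complex to the residue field splits into finite complexes, one for each vertex. We show that these have homology only in degree $d$. Second, we take for $V$ a tensor product of copies of $k^n$, each with its own embedding of $k$. The boundary matrices are then functions on a power of the curve $\mathrm{Spec}\,\OS$. Modulo $I$ they become the boundary matrices with trivial coefficients. A large drop in rank would force a non-zero minor to have more zeros than its poles allow.

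Several ingredients have precedents. The splitting at the vertices is a form of Morse theory in the sense of Bestvina and Brady \cite{BB}, as applied to buildings in \cite{BW,BKW}. Proposition \ref{prop link} is a homological variant of Schulz's theorem on hemisphere complexes \cite{Schulz}. For the standard representation of $\SL_n$, our local complex is close to one used by Lusztig \cite{Lusztig}. Lattices in coefficient systems on buildings appear in work of Grosse-Kl\"onne \cite{GK} and Vign\'eras \cite{Vigneras}. The estimate of minors is modelled on the determinant bound of \cite{Luck94}. In characteristic zero, algebraic coefficients and congruence towers were compared by Marshall \cite{Marshall}, following Calegari and Emerton \cite{CE}.

Three problems remain outside the reach of this method. It says nothing about coefficients $\mathbb{F}_\ell$ with $\ell\neq p$. It does not cover subgroups, such as those of type $\Gamma_0(I)$, that lie in no deep principal congruence subgroup. Finally, it bounds the number of generators of the $p$-torsion in homology, but not its order.

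\subsection*{Overview of the article}
Section \ref{sec prelim} recalls the facts on buildings and reduction theory that we need, and introduces toral representations. Section \ref{sec links} computes the homology of descending links. Section \ref{sec toral} bounds homology with toral coefficients and proves Theorem \ref{thm vanishing}. Section \ref{sec modp} passes to trivial coefficients and proves Theorems \ref{thm growth} and \ref{thm relative}. Theorem \ref{thm SL2} is proved in Section \ref{sec SL2}, and Section \ref{sec examples} contains examples.

\section{Preliminaries on Bruhat--Tits buildings}\label{sec prelim}

\subsection{On the local structure of $X$}\label{subsec local}

Put $\cG=\prod_{v\in\cS}\bG(k_v)$, and let $|\cdot|_v$ be the normalized absolute value of $k_v$. In \S\ref{subsec local}, \S\ref{subsec toral}, \S\ref{sec links} and \S\ref{sec toral} the global field plays no role. There $\cG$ may be any finite product of simply connected semisimple groups over local fields of characteristic $p$.

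For each $v$ choose a maximal $k_v$-split torus $\mathbf{T}_v$, with apartment $\A_v$, and a minimal parabolic subgroup containing it, with unipotent radical $\mathbf{N}_v$. Put $\A=\prod_v\A_v$ and $N=\prod_v\mathbf{N}_v(k_v)$. We use the following standard facts \cite{BT}, \cite[\S\S2--3]{Tits}.

\begin{itemize}
\item[(B1)] The complex $X$ is locally finite and CAT(0). Its cells are products of simplices, so each has at most $2^d$ vertices. The group $\cG$ has finitely many orbits of cells, and the stabilizer of a cell fixes it pointwise.
\item[(B2)] Any two cells lie in a $\cG$-translate of $\A$. Every $N$-orbit in $X$ meets $\A$ in exactly one point.
\item[(B3)] The link $\Delta$ of a vertex $x\in\A$ is the Tits building of a product of reductive groups over finite fields of characteristic $p$. The stabilizer $N_x$ acts on $\Delta$ through the group $U$ of rational points of the unipotent radical of a Borel subgroup, and it maps onto $U$.
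\end{itemize}

By (B2), every cell containing a point $x\in\A$ is the $N_x$-translate of a unique cell of $\A$.

\subsection{Toral representations}\label{subsec toral}

Let $\kappa$ be an algebraic closure of $\mathbb{F}$. Let $F=\kappa((T^{\mathbb{R}}))$ be the field of Hahn series, with $|T^a|=\exp(-a)$. Its residue field is $\kappa$, and $|F^\times|=\mathbb{R}_{>0}$. Write $k_v=\mathbb{F}_{q_v}((\pi_v))$ and fix an $\mathbb{F}$-embedding of $\mathbb{F}_{q_v}$ in $\kappa$. For $\varepsilon>0$, the substitution $\pi_v\mapsto T^{\varepsilon\log q_v}$ defines an embedding
\[
\iota_{v,\varepsilon}:k_v\to F,\qquad|\iota_{v,\varepsilon}(a)|=|a|_v^{\varepsilon}.
\]
All norms below are ultrametric.

\begin{definition}
A \emph{toral representation} is a finite-dimensional representation $V$ of $\cG$ over $F$, together with norms $(|\cdot|_x)_{x\in X}$ and an ordered basis $(e_j)$, such that:
\begin{itemize}
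\item[(T1)] $|gw|_{gx}=|w|_x$ for all $g\in\cG$, $w\in V$ and $x\in X$;
\item[(T2)] there are affine functions $f_j$ on $\A$ with $\big|\sum_ja_je_j\big|_x=\max_j|a_j|\exp f_j(x)$ for all $x\in\A$;
\item[(T3)] $N$ acts by upper unitriangular matrices in the basis $(e_j)$.
\end{itemize}
An index $j$ is \emph{degenerate} if $f_j$ is constant on some edge of $\A$. We write $\theta(V)\in[0,1]$ for the proportion of degenerate indices.
\end{definition}

\begin{lemma}\label{lem toral}
\begin{itemize}
\item[(a)] Let $W$ be an algebraic representation of $\bG$ over $k_v$, and let $\varepsilon>0$. Then $W^{(\varepsilon)}=W\otimes_{\iota_{v,\varepsilon}}F$ is toral, for a basis of $\mathbf{T}_v$-eigenvectors. If $e_j$ has weight $\mu_j$, then $f_j$ factors through $\A_v$ and
\begin{equation}\label{eq slope}
f_j(tx)=f_j(x)-\varepsilon\log|\mu_j(t)|_v\qquad(t\in\mathbf{T}_v(k_v)).
\end{equation}
\item[(b)] The tensor product of two toral representations is toral. Its affine functions are the sums $f_j+f'_{j'}$.
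\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $\bG\to\mathrm{GL}(W)$ is a closed immersion. Landvogt's theorem \cite[Thm.~2.2.1]{Landvogt} gives a $\bG(k_v)$-equivariant map from the building of $\bG(k_v)$ to the extended building of $\mathrm{GL}(W)$, which is the space of norms on $W$. It sends $\A_v$ affinely into the apartment of a maximal split torus containing $\mathbf{T}_v$. Hence the weight spaces of $W$ are orthogonal for each norm $|\cdot|_x$ with $x\in\A_v$. Equivariance gives $|w|_{tx}=|\mu(t)|_v^{-1}|w|_x$ for $w$ of weight $\mu$. So, on each weight space, $|\cdot|_x$ is a fixed norm multiplied by the exponential of an affine function of $x$. These properties pass to subrepresentations. After adding a faithful summand, they therefore hold for every $W$.

Choose an orthogonal basis in each weight space. Order the resulting basis by decreasing values of the weights on a regular dominant cocharacter. Then $N$ acts by upper unitriangular matrices.

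A norm on $W$ with orthogonal basis $(w_j)$ gives a norm on $W^{(\varepsilon)}$, for which the $w_j$ are orthogonal and have norms $|w_j|^\varepsilon$. This norm does not depend on the basis. Indeed, two bases with prescribed norms define the same norm exactly when the transition matrix satisfies $|c_{ij}|\,|w_i|\leq|w'_j|$ and its inverse satisfies the analogous inequalities. These conditions are preserved by raising to the power $\varepsilon$. This proves (a). They are also preserved by tensor products, which proves (b) for the lexicographic order on the product basis.
\end{proof}

\subsection{On the quotient $\Gamma\backslash X$}

Fix a vertex $x_0\in X$. The \emph{depth} of a cell $\sigma$ is $\delta(\sigma)=\max_{y\in\sigma}\dist(y,\Gamma x_0)$. The next lemma is the usual proof that $\Gamma$ has finite covolume, with the rate of convergence recorded.

\begin{lemma}\label{lem cusp}
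There is $c>0$ such that $\sum_{\sigma\in\Gamma\backslash X}\exp(c\,\delta(\sigma))/\#\Gamma_\sigma<\infty$.
\end{lemma}

\begin{proof}
If $\bG$ is $k$-anisotropic, then $\Gamma\backslash X$ is finite \cite{Harder69}. Otherwise, let $\mathbf{T}$ be a maximal $k$-split torus, and let $\mathbf{U}$ be the unipotent radical of a minimal $k$-parabolic subgroup containing it. Fix $v\in\cS$, and put $a_\lambda=\lambda(\pi_v^{-1})\in\cG$ for each dominant cocharacter $\lambda$ of $\mathbf{T}$. By reduction theory \cite{Harder69,Springer}, there are a finite set $\Xi\subset\bG(k)$ and a finite set $\Omega$ of cells such that every cell is $\Gamma$-equivalent to some $\xi a_\lambda\omega$, with $\xi\in\Xi$ and $\omega\in\Omega$. This cell has depth at most $C(1+\|\lambda\|)$.

Let $U'$ be a compact open subgroup of $\mathcal{U}=\prod_{w\in\cS}\mathbf{U}(k_w)$ that fixes the cells of $\Omega$. The Haar measure of $a_\lambda U'a_\lambda^{-1}$ grows exponentially with $\|\lambda\|$. The group $\xi^{-1}\Gamma\xi\cap\mathcal{U}$ is a lattice in $\mathcal{U}$. Its intersection with a compact open subgroup has order at least the measure of that subgroup divided by the covolume. Hence the order of the stabilizer of $\xi a_\lambda\omega$ in $\Gamma$ grows exponentially with $\|\lambda\|$, and the series converges for small $c$.
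\end{proof}

\begin{lemma}\label{lem free}
\begin{itemize}
\item[(a)] Every matrix entry $a$ of an element $\gamma\in\Gamma$ satisfies $\log|a|_v\leq C(1+\dist(x_0,\gamma x_0))$ for all $v\in\cS$.
\item[(b)] There is $c_0>0$ such that, for $|I|$ large, $\Gamma(I)$ acts freely on the set of cells of depth at most $c_0\log|I|$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem toral} to $k_v^n$ with $\varepsilon=1$. By (T2) and (B2), the functions $x\mapsto\log|w|_x$ are uniformly Lipschitz. Since $|\gamma w|_{x_0}=|w|_{\gamma^{-1}x_0}$, statement (a) follows.

Let $1\neq\gamma\in\Gamma(I)$. A non-zero entry $a$ of $\gamma-1$ lies in $I$, so
$\prod_{v\in\cS}|a|_v=\#(\OS/a\OS)\geq|I|$.
By (a), we get $\log|I|\leq C(1+\dist(x_0,\gamma x_0))$. If $\gamma$ fixes a cell $\sigma$, then some $\Gamma$-conjugate of $\gamma$ moves $x_0$ by at most $2\delta(\sigma)$. This conjugate lies in $\Gamma(I)$, which gives (b).
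\end{proof}

\section{On the homology of descending links}\label{sec links}

Let $x\in\A$ be a vertex, and let $\Delta$ and $U$ be as in (B3). Let $Z$ be the infinite cone over $\Delta$, that is, the tangent cone of $X$ at $x$. It contains the tangent space $E\cong\mathbb{R}^d$ of $\A$, which meets every $U$-orbit exactly once. We write $\rho:Z\to E$ for the quotient map.

\begin{lemma}\label{lem series}
There are normal subgroups $U=U_0\supseteq U_1\supseteq\dots\supseteq U_r=1$ of $U$, and non-zero linear forms $\alpha_1,\dots,\alpha_r$ on $E$, with the following property. The group $U_{a-1}/U_a$ acts on $U_a\backslash Z$ trivially above $\{\alpha_a\geq0\}$, and freely above $\{\alpha_a<0\}$.
\end{lemma}

\begin{proof}
List the positive relative roots of the finite reductive groups in (B3) as $\alpha_1,\dots,\alpha_r$, by non-decreasing height. Divisible roots are included. Let $U_a$ be generated by the root groups $U_{\alpha_b}$ with $b>a$. By the commutator relations and the product decomposition of $U$ \cite[\S21]{Borel}, the subgroup $U_a$ is normal in $U$, and $U_{a-1}/U_a\cong U_{\alpha_a}/U_{2\alpha_a}$. Here $U_{2\alpha}=1$ if $2\alpha$ is not a root.

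The stabilizer $U_y$ of a point $y\in E$ is the product of the groups $U_\alpha$ with $\alpha>0$ and $\alpha(y)\geq0$. Thus the image of $U_y\cap U_{a-1}$ in $U_{a-1}/U_a$ is the whole group if $\alpha_a(y)\geq0$, and is trivial otherwise. By normality, the same holds for the stabilizer of $uy$, for every $u\in U$.
\end{proof}

Let $f$ be a linear form on $E$ that vanishes on no edge of $\A$ issuing from $x$. Let $\Delta_f$ be the full subcomplex of $\Delta$ on the vertices at which $f\circ\rho<0$. We make no assumption on the position of $f$ with respect to the positive roots, nor on the size of the residue fields.

\begin{proposition}\label{prop link}
One has $\widetilde H_i(\Delta_f,\kappa)=0$ for all $i<d-1$.
\end{proposition}

\begin{proof}
For an open convex set $O\subseteq E$, let $Z_a(O)$ be the part of $U_a\backslash Z$ lying above $O\cap\{f\leq0\}$. We prove by induction on $a$ that
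\begin{equation}\label{eq Hc}
H^i_c(Z_a(O),\kappa)=0\qquad\text{for all } i<d\text{ and all } O.
\end{equation}

For $a=0$, the space $Z_0(O)$ is the complement in $O$ of the open convex set $O^+=O\cap\{f>0\}$. A non-empty open convex set has compactly supported cohomology $\kappa$ in degree $d$, and none in other degrees. If $O^+$ is empty, this gives \eqref{eq Hc}. Otherwise $H_c^d(O^+,\kappa)\to H_c^d(O,\kappa)$ is an isomorphism, and $Z_0(O)$ has no compactly supported cohomology at all.

Let $a\geq1$, and put $Q=U_{a-1}/U_a$ and $O'=O\cap\{\alpha_a<0\}$. Let $\varphi:Z_a(O)\to Z_{a-1}(O)$ be the quotient by $Q$. It is proper with finite fibres, so
\[
H^i_c(Z_a(O),\kappa)=H^i_c(Z_{a-1}(O),\varphi_*\kappa).
\]
By Lemma \ref{lem series}, the map $\varphi$ is a Galois covering with group $Q$ over the open set $Z_{a-1}(O')$, and it is bijective elsewhere. Hence $\varphi_*\kappa/\kappa$ is the extension by zero of the local system on $Z_{a-1}(O')$ attached to the $Q$-module $\kappa[Q]/\kappa$. Since $Q$ is a $p$-group and $\kappa$ has characteristic $p$, all composition factors of this module are trivial. So the local system is an iterated extension of constant sheaves. The induction hypothesis for $O$ and for $O'$ now gives \eqref{eq Hc}.

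Take $a=r$ and $O=E$. The space $Z_r(E)$ is the infinite cone over $\Delta'=\{f\circ\rho\leq0\}\subseteq\Delta$, so that $H^i_c(Z_r(E),\kappa)=\widetilde H^{i-1}(\Delta',\kappa)$. The function $f\circ\rho$ is linear on the cone over each simplex, and non-zero at each vertex. Shrinking the coordinates of the positive vertices to zero is therefore a deformation retraction of $\Delta'$ onto $\Delta_f$.
\end{proof}

\section{Homology with toral coefficients}\label{sec toral}

Let $V$ be a toral representation. The \emph{reduction} of a normed $F$-vector space $W$ is the $\kappa$-vector space
\[
\overline W=\{w:|w|\leq1\}/\{w:|w|<1\}.
\]
Since $|F^\times|=\mathbb{R}_{>0}$, an orthogonal basis of $W$ can be rescaled to be orthonormal, and it then reduces to a basis of $\overline W$. A map between such spaces that does not increase norms has a reduction, whose rank is at most that of the map.

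Let $\sigma$ be a compact convex polytope contained in a cell of $X$. Until \S\ref{sec SL2}, it will simply be a cell. Put
\[
|w|_\sigma=\max_{y\in\sigma}|w|_y,
\]
and let $\oV_\sigma$ be the reduction of $V$ for this norm. For a face $\tau$ of $\sigma$ we have $|w|_\tau\leq|w|_\sigma$, whence a map $\oV_\sigma\to\oV_\tau$. For a vertex $x$ of $\sigma$, define
\[
\oV_{\sigma,x}=\bigcap_{y\neq x}\ker\big(\oV_\sigma\to\oV_y\big),
\]
where $y$ runs through the other vertices of $\sigma$. These constructions are $\cG$-equivariant.

Suppose that $\sigma\subset\A$. The basis $(e_j)$ is orthogonal for $|\cdot|_\sigma$, and $\log|e_j|_\sigma=\max_\sigma f_j$. So the vectors $T^{\max_\sigma f_j}e_j$ reduce to a basis $(e_{j,\sigma})$ of $\oV_\sigma$. The map $\oV_\sigma\to\oV_\tau$ sends $e_{j,\sigma}$ to $e_{j,\tau}$ if $\max_\tau f_j=\max_\sigma f_j$, and to $0$ otherwise. Consequently,
\begin{equation}\label{eq Vsx}
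\oV_{\sigma,x}=\big\langle e_{j,\sigma}: f_j|_\sigma\text{ attains its maximum only at }x\big\rangle.
\end{equation}
By equivariance, we obtain three facts for every cell $\sigma$ of $X$.
\begin{itemize}
\item[(I)] The sum of the spaces $\oV_{\sigma,x}$ over the vertices of $\sigma$ is direct. Its codimension in $\oV_\sigma$ is at most $\theta(V)\dim V$.
\item[(II)] If $\tau$ is a face of $\sigma$ not containing $x$, then $\oV_{\sigma,x}$ maps to zero in $\oV_\tau$.
\item[(III)] If $\tau$ is a face of $\sigma$ containing $x$, then $\oV_{\sigma,x}$ maps injectively to $\oV_{\tau,x}$.
\end{itemize}
For (I), note that an affine function whose maximum on $\sigma$ is attained at two vertices is constant on an edge.

By (II) and (III), for each vertex $x$ the space
\[
D_x=\bigoplus_{\sigma\ni x}\oV_{\sigma,x}
\]
is a subcomplex of the cellular chain complex $\bigoplus_\sigma\oV_\sigma$.

\begin{lemma}\label{lem local}
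Let $\nu_x$ be the number of cells containing $x$. Then $\dim H_i(D_x)\leq\nu_x\,\theta(V)\dim V$ for all $i<d$.
\end{lemma}

\begin{proof}
We may assume that $x\in\A$. By (III), we can regard each $\oV_{\sigma,x}$ as a subspace of $\oV_x$. The differential of $D_x$ is then given by signed inclusions.

Let $\oV^j\subseteq\oV_x$ be the span of $e_{1,x},\dots,e_{j,x}$. By (T1) and (T3), the group $N_x$ preserves this flag and acts trivially on each quotient $\oV^j/\oV^{j-1}=\kappa$. Filter $D_x$ by the subspaces $\oV_{\sigma,x}\cap\oV^j$.

A cell containing $x$ has the form $\sigma=u\sigma_0$, with $u\in N_x$ and $\sigma_0\subset\A$. Since $\oV_{\sigma,x}=u\oV_{\sigma_0,x}$, the cells $\sigma$ and $\sigma_0$ have the same $j$-th graded piece inside $\oV^j/\oV^{j-1}$. By \eqref{eq Vsx}, this piece is $\kappa$ if $f_j$ strictly decreases along every edge of $\sigma_0$ issuing from $x$, and it is $0$ otherwise.

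If $j$ is not degenerate, the $j$-th graded complex is thus the augmented chain complex of $\Delta_f$, shifted by one, where $f$ is the linear part of $f_j$. By Proposition \ref{prop link}, it has no homology in degrees below $d$. If $j$ is degenerate, the graded complex has dimension at most $\nu_x$.
\end{proof}

A vertex of a subcomplex $Y\subseteq X$ is called \emph{interior} if all cells of $X$ containing it belong to $Y$. For a group $\Lambda$ acting on $Y$, we write $C_\bullet(Y)\otimes_\Lambda V$ for the coinvariants of the diagonal action.

\begin{proposition}\label{prop morse}
Let $\Lambda\subset\cG$ be a subgroup, and let $Y$ be a $\Lambda$-invariant subcomplex of $X$. Assume that $\Lambda$ acts freely on the cells of $Y$, with a finite number $a$ of orbits. Let $a'$ be the number of orbits of cells of $Y$ having a vertex that is not interior. Then, for all $i<d$,
\[
\dim_FH_i\big(C_\bullet(Y)\otimes_\Lambda V\big)\leq2^{d+1}\big(\theta(V)\,a+a'\big)\dim V.
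\]
\end{proposition}

\begin{proof}
The complex is a direct sum of copies of $V$, indexed by representatives $\sigma$ of the orbits. Give it the maximum of the norms $|\cdot|_\sigma$. By (T1), this does not depend on the representatives, and the differential does not increase norms. Since reduction does not increase ranks, it suffices to bound the homology of the reduced complex
\[
\overline C_\bullet=\Big(\bigoplus_{\sigma\subseteq Y}\oV_\sigma\Big)_\Lambda.
\]

Let $D_x^Y\subseteq D_x$ be the part indexed by cells of $Y$. By (I) and the freeness of the action, $\overline C_\bullet$ contains the subcomplex $\bigoplus_xD_x^Y$, where $x$ runs through representatives of the orbits of vertices. The quotient has dimension at most $\theta(V)\,a\dim V$.

If $x$ is interior, then $D_x^Y=D_x$. There are at most $2^da$ orbits of pairs $(x,\sigma)$ with $x$ a vertex of $\sigma$. So, by Lemma \ref{lem local}, the interior vertices contribute at most $2^d\theta(V)\,a\dim V$ to the homology in degree $i$. The complexes $D_x^Y$ at the other vertices have total dimension at most $2^da'\dim V$. Adding the three bounds gives the result.
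\end{proof}

\begin{proof}[Proof of Theorem \ref{thm vanishing}]
Take $\cG=\mathbf{H}(K)$ and $V=W^{(1)}$. The direction of an edge of $\A$ is the common kernel of $d-1$ linearly independent roots. By \eqref{eq slope}, the function $f_j$ is constant on that edge exactly when $\mu_j$ lies in the span of these roots. Hence $\theta(V)=0$.

The group $\Lambda$ is finitely generated and linear, hence residually finite. Its cell stabilizers are finite and fall into finitely many conjugacy classes. So some normal subgroup $\Lambda'$ of finite index acts freely on the cells of $X$. Proposition \ref{prop morse} with $Y=X$ gives $H_i(\Lambda',W)\otimes_KF=0$ for $i<d$. The Lyndon--Hochschild--Serre spectral sequence gives the same vanishing for $\Lambda$. Finally, $H^i(\Lambda,W)$ is dual to $H_i(\Lambda,W^*)$, and $W^*$ also satisfies the hypothesis.
\end{proof}

\section{Mod $p$ homology and the Euler--Poincar\'e characteristic}\label{sec modp}

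Let $G$ have finite index in $\Gamma(I)$, and put $D=\log|I|$. A cell is called \emph{stable} if its stabilizer in $G$ is trivial. For each cell $\sigma$ one has
\[
\sum_{\tau\in G\backslash\Gamma\sigma}\frac{1}{\#G_\tau}=\frac{[\Gamma:G]}{\#\Gamma_\sigma}.
\]
Lemma \ref{lem cusp} therefore gives
\begin{equation}\label{eq moment}
\sum_{\tau\in G\backslash X,\ \tau\text{ stable}}\exp(c\,\delta(\tau))\leq C\,[\Gamma:G].
\end{equation}

For now we assume that $D$ is large. Let $Y$ be the subcomplex of cells of depth at most $c_0D$. It is $\Gamma$-invariant and cocompact, and its cells are stable by Lemma \ref{lem free}.

\subsection{The coefficient module}

Let $l\geq1$ be an integer, to be chosen later, and put $m=ls$. Consider
\[
R=\OS\otimes_{\mathbb{F}}\cdots\otimes_{\mathbb{F}}\OS,\qquad
\mathcal{V}=\OS^n\otimes_{\mathbb{F}}\cdots\otimes_{\mathbb{F}}\OS^n,
\]
with $m$ factors indexed by the pairs $(v,b)\in\cS\times\{1,\dots,l\}$. Then $\mathcal{V}$ is a free $R$-module of rank $n^m$, on which $\Gamma$ acts diagonally. Let $J\subset R$ be the ideal generated by the $m$ copies of $I$. The group $G$ acts trivially on $\mathcal{V}/J\mathcal{V}$.

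Choose positive real numbers $\varepsilon_{v,b}$ that are linearly independent over $\mathbb{Q}$. The embeddings $\iota_{v,\varepsilon_{v,b}}$ define a ring homomorphism $R\to F$. By Lemma \ref{lem toral}, the representation
\[
V=\mathcal{V}\otimes_RF=\bigotimes_{(v,b)}(k_v^n)^{(\varepsilon_{v,b})}
\]
is toral.

\begin{lemma}\label{lem theta}
One has $\theta(V)\leq C(1-1/n)^l$. If $\bG=\SL_n$, or if $\bG$ is the norm one group of a central simple algebra in its regular representation, then $\theta(V)=0$ for every $l$.
\end{lemma}

\begin{proof}
The edges of $\A$ have finitely many directions. Each is parallel to one factor $\A_v$, and is given there by a non-trivial cocharacter $\eta$ of $\mathbf{T}_v$. A basis vector of $V$ is a tensor product of weight vectors. Let $\mu_1,\dots,\mu_l$ be the weights of its factors of indices $(v,1),\dots,(v,l)$. By \eqref{eq slope}, its affine function is constant in the direction $\eta$ exactly when
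\[
\sum_b\varepsilon_{v,b}\langle\mu_b,\eta\rangle=0.
\]
This forces all the integers $\langle\mu_b,\eta\rangle$ to vanish. Since $k_v^n$ is faithful, at least one of its $n$ weights is non-zero on $\eta$. The first assertion follows.

In the two special cases, $\bG(k_v)=\SL_r(\mathfrak{D})$ for a division algebra $\mathfrak{D}$, and the weights are the $r$ coordinates of the diagonal torus. Up to scaling, an edge direction has $a$ coordinates equal to $r-a$ and $r-a$ coordinates equal to $-a$, with $0<a<r$. None of them is zero.
\end{proof}

\subsection{Comparison with trivial coefficients}

For $h\geq0$, consider the $\mathbb{F}$-vector space
\[
L(h)=\{a\in\OS:\log|a|_v\leq h\text{ for all }v\in\cS\}.
\]
Note that $L(h)L(h')\subseteq L(h+h')$.

\begin{lemma}\label{lem zeros}
If $L(h)^{\otimes m}\cap J^{t}\neq0$, then $t\leq msh/D$.
\end{lemma}

\begin{proof}
Put $\nu=\lfloor sh/D\rfloor+1$. A non-zero element $a\in I^\nu$ satisfies $\sum_{v\in\cS}\log|a|_v\geq\nu D>sh$. Hence $L(h)$ injects into $\OS/I^\nu$, and so $L(h)^{\otimes m}$ injects into $(\OS/I^\nu)^{\otimes m}$. The image of $J^t$ in the latter ring is zero as soon as $t>m(\nu-1)$.
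\end{proof}

\begin{proposition}\label{prop compare}
For every $i$,
\[
\dim H_i(G\backslash Y,\Fp)\leq\frac{\dim_FH_i(C_\bullet(Y)\otimes_GV)}{\dim V}+C\,[\Gamma:G]\,\frac{l}{D}.
\]
\end{proposition}

\begin{proof}
Fix a degree, and let $\partial$ be the differential in that degree of the complex of free $R$-modules $C_\bullet(Y)\otimes_G\mathcal{V}$. Let $r$ be the rank of $\partial\otimes_RF$. Let $r_0$ be $n^m$ times the rank of the differential of $C_\bullet(G\backslash Y,\Fp)$ in the same degree. Since $\dim V=n^m$, it suffices to prove in each degree that
\begin{equation}\label{eq ranks}
r-r_0\leq C\,n^m\,[\Gamma:G]\,l/D.
\end{equation}
We may assume that $r>r_0$. The ideal $\mathfrak{a}\subseteq R$ generated by the $r\times r$ minors of $\partial$ is non-zero, and it does not depend on the choice of bases. We compute it in two bases.

Orient the cells $\Gamma$-invariantly, and choose representatives $\tau$ of the $G$-orbits of cells of $Y$. The first basis consists of the elements $\tau\otimes e$, with $e$ in the standard basis of $\mathcal{V}$. A face $g\tau'$ of $\tau$, with $g\in G$, contributes $\pm g^{-1}$ to the block of index $(\tau',\tau)$. Since $g\equiv1$ modulo $J$, the matrix of $\partial$ is $A_0+A_1$, where $A_0$ has entries in $\Fp$ and rank $r_0$, and $A_1$ has entries in $J$. Expand an $r\times r$ minor by multilinearity in the columns. The terms with more than $r_0$ columns from $A_0$ vanish. Therefore
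\begin{equation}\label{eq aJ}
\mathfrak{a}\subseteq J^{\,r-r_0}.
\end{equation}

For the second basis, choose $\gamma_\tau\in\Gamma$ with $\dist(\tau,\gamma_\tau x_0)\leq\delta(\tau)$, and use the elements $\tau\otimes\gamma_\tau e$. The face $g\tau'$ now contributes $\pm\gamma$, where $\gamma=\gamma_{\tau'}^{-1}g^{-1}\gamma_\tau$. The points $\gamma_\tau x_0$ and $g\gamma_{\tau'}x_0$ are both within distance $\delta(\tau)$ of $\tau$. Hence
\[
\dist(x_0,\gamma x_0)\leq2\delta(\tau)+C.
\]
By Lemma \ref{lem free}(a), all entries in the $n^m$ columns attached to $\tau$ lie in $L\big(C(1+\delta(\tau))\big)^{\otimes m}$. So every minor lies in $L(h)^{\otimes m}$, where
\[
h=C\,n^m\sum_\tau(1+\delta(\tau)).
\]
By \eqref{eq moment}, we have $h\leq C\,n^m[\Gamma:G]$. Thus $\mathfrak{a}$ contains a non-zero element of $L(h)^{\otimes m}$. Now \eqref{eq aJ} and Lemma \ref{lem zeros} give $r-r_0\leq msh/D$, which is \eqref{eq ranks}.
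\end{proof}

\begin{corollary}\label{cor Y}
For all $i<d$ one has $\dim H_i(G\backslash Y,\Fp)\leq C\,[\Gamma:G]\,(\log D)/D$. In the special cases of Lemma \ref{lem theta}, the factor $\log D$ can be omitted.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop morse} with $\Lambda=G$. By \eqref{eq moment}, we have $a\leq C[\Gamma:G]$. A cell with a vertex that is not interior has depth at least $c_0D-C$. So \eqref{eq moment} also gives $a'\leq C[\Gamma:G]/D$. Together with Proposition \ref{prop compare}, this yields
\[
\dim H_i(G\backslash Y,\Fp)\leq C\,[\Gamma:G]\Big(\theta(V)+\frac{l}{D}\Big),
\]
where $C$ does not depend on $l$. By Lemma \ref{lem theta}, it suffices to take $l=\lceil n\log D\rceil$ in general, and $l=1$ in the special cases.
\end{proof}

\subsection{Proofs of the growth theorems}

\begin{proof}[Proof of Theorem \ref{thm growth}]
The group $\Gamma$ is of type $F_{d-1}$. For isotropic $\bG$ this is the Rank Theorem \cite{BKW}. For anisotropic $\bG$ it holds because $\Gamma$ acts properly and cocompactly on $X$. So there is a contractible free $\Gamma$-complex $\mathcal{E}$ whose $(d-1)$-skeleton $\mathcal{E}'$ has finitely many orbits of cells. In particular $\dim H_i(G,\Fp)\leq C[\Gamma:G]$ for $i<d$. This settles the case of bounded $D$.

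Since $X$ is contractible, there is a $\Gamma$-map $\psi:\mathcal{E}\to X$. For large $D$ we have $\psi(\mathcal{E}')\subseteq Y$. The inclusion of $\mathcal{E}'$ in $\mathcal{E}$ then factors as
\[
\mathcal{E}'\xrightarrow{\ (\mathrm{id},\psi)\ }\mathcal{E}\times Y\longrightarrow\mathcal{E}.
\]
The map $H_i(G\backslash\mathcal{E}',\Fp)\to H_i(G,\Fp)$ is onto for $i<d$. Since $G$ acts freely on $Y$, the space $G\backslash(\mathcal{E}\times Y)$ is homotopy equivalent to $G\backslash Y$. Hence $H_i(G,\Fp)$ is a quotient of $H_i(G\backslash Y,\Fp)$, and Corollary \ref{cor Y} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm relative}]
The complex $C_\bullet(X,X_\infty)\otimes_G\Fp$ has a basis indexed by the orbits of stable cells. By \eqref{eq moment}, its dimension is at most $C[\Gamma:G]$, which settles the case of bounded $D$.

For large $D$, it contains $C_\bullet(G\backslash Y,\Fp)$ as a subcomplex, of codimension at most $C[\Gamma:G]/D$. So we may replace the relative homology by that of $G\backslash Y$. The degrees $i<d$ are then covered by Corollary \ref{cor Y}. By Lemma \ref{lem cusp}, the Euler characteristic of $G\backslash Y$ is
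\[
[\Gamma:G]\sum_{\sigma\in\Gamma\backslash Y}\frac{(-1)^{\dim\sigma}}{\#\Gamma_\sigma}
=[\Gamma:G]\big(\chi(\Gamma)+O(1/D)\big).
\]
Since $Y$ has dimension at most $d$ and $(-1)^d\chi(\Gamma)>0$, the estimate in degree $d$ follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor lattices}]
We use the arithmeticity theorem of Margulis and Venkataramana \cite[Ch.~IX]{Margulis}, \cite{Venkataramana}. Together with residual finiteness, it shows that a subgroup $\Lambda_1$ of finite index in $\Lambda$ is isomorphic to a subgroup of finite index in a group $\Gamma$ as in \S\ref{sec intro}, with the same $p$ and $d$. Take $\Lambda_0=\Lambda_1\cap\Gamma(I)$ with $|I|$ large, and apply Theorem \ref{thm growth}.
\end{proof}

\section{Relative homology of $\mathcal{S}$-arithmetic subgroups of $\mathrm{SL}_2$}\label{sec SL2}

Here $\bG=\SL_2$, so that $X$ is a product of $s$ trees. To obtain exact vanishing we must remove the term $a'$ of Proposition \ref{prop morse}. We do so by cutting $X$ along horospheres.

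A point $y$ of the tree at $v$ is a homothety class of norms on $k_v^2$. Let $\|\cdot\|_y$ be the representative such that $\|w\|_y\|w'\|_y\geq|\det(w,w')|_v$, with equality for orthogonal bases. For $v\notin\cS$, let $\|\cdot\|_v$ be the maximum norm. If $\xi\in\mathbb{P}^1(k)$ is spanned by $w\in k^2$, put
\[
B_\xi(x)=-\sum_{v\in\cS}\log\|w\|_{x_v}-\sum_{v\notin\cS}\log\|w\|_v.
\]
By the product formula, this does not depend on $w$, and $B_\xi+B_{\xi'}\leq0$ for $\xi\neq\xi'$. The functions $B_\xi$ are concave and uniformly Lipschitz, and $\Gamma$ permutes them.

Choose a large number $t$ that is not the value of any $B_\xi$ at a vertex. The horoballs $\{B_\xi\geq t\}$ are convex and pairwise disjoint, and no cell meets two of them. Let $X_t$ be the set where $B_\xi\leq t$ for all $\xi$. It is $\Gamma$-cocompact. Indeed, in the notation of Lemma \ref{lem cusp}, the function $B_{\xi\infty}$ tends to infinity with $\lambda$ on the cells $\xi a_\lambda\omega$.

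Let $\mathcal{L}_\bullet$ be the cellular chain complex of $X_t$ relative to the horospheres $\{B_\xi=t\}$. It has a basis formed by the \emph{truncated cubes}, which are the non-empty intersections of $X_t$ with cells of $X$. By excision, it computes the homology of $X$ relative to the horoballs. This homology is concentrated in degree $1$, where it equals $\St=\ker(\mathbb{Z}[\mathbb{P}^1(k)]\to\mathbb{Z})$.

\begin{proof}[Proof of Theorem \ref{thm SL2}]
Recall that $H_i(G\bmod G_\sigma,M)=H_{i-1}(G,\St\otimes M)$. By \cite[Thm.~2.4]{AB}, these groups vanish for $i>s$, and the alternating sum of their dimensions is $\chi(G)\dim M$. So it suffices to prove that they vanish for $i<s$.

By the Lyndon--Hochschild--Serre spectral sequence, we may replace $G$ by a normal subgroup of finite index. By Lemma \ref{lem free}, we may then assume that $G\subseteq\Gamma$ acts freely on $X_t$. In this case the relative homology is that of the finite-dimensional complex $\mathcal{L}_\bullet\otimes_GM$.

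This complex is defined over the domain $R=\OS^{\otimes s}$, whose fraction field is $\mathbb{K}$. Ranks can only drop under a homomorphism $R\to F$. We may therefore replace $M$ by the toral representation
\[
V=\bigotimes_{v\in\cS}\big(\mathrm{Sym}^{n_v}k_v^2\big)^{(\varepsilon_v)},
\]
where the $\varepsilon_v>0$ are linearly independent over $\mathbb{Q}$.

Every cube lies in an apartment having a given $\xi$ as an end in each factor. On such an apartment use the coordinates $b_v=-\log\|w\|_{x_v}$, and let $(\mathbf{u}_v)$ be the corresponding basis of directions. Up to additive constants, $B_\xi=\sum_vb_v$. By \eqref{eq slope}, each affine function of $V$ is $f=\sum_v\varepsilon_vm_vb_v$ up to a constant, where the $m_v$ are odd integers. An edge of a truncated cube has direction $\mathbf{u}_v$, or $\mathbf{u}_{v'}-\mathbf{u}_v$ with $v'\neq v$. No $f$ is constant in any of these directions.

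Give each truncated cube $\sigma$ the norm $|\cdot|_\sigma$ of \S\ref{sec toral}. By \eqref{eq Vsx}, we have $\oV_\sigma=\bigoplus_x\oV_{\sigma,x}$. As in Proposition \ref{prop morse}, the reduction of $\mathcal{L}_\bullet\otimes_GV$ is thus a direct sum of complexes $D_x$. Here $x$ runs through representatives of the vertices of the truncated cubes, and $D_x$ is the sum of the spaces $\oV_{\sigma,x}$ over the truncated cubes with vertex $x$. It remains to see that $H_i(D_x)=0$ for $i<s$.

Suppose that $x$ is a vertex of $X$. By \eqref{eq Vsx}, the subspace $\oV_{\sigma,x}\subseteq\oV_x$ depends only on the directions of the edges of $\sigma$ at $x$. So truncation does not change $D_x$, and Lemma \ref{lem local} applies with $\theta(V)=0$.

Otherwise, $x$ is the point where a horosphere $\{B_\xi=t\}$ crosses an edge $\sigma_v$ in the direction of some place $v$. The truncated cubes with vertex $x$ come from the products $\sigma_v\times\prod_{v'\neq v}\sigma_{v'}$, where $\sigma_{v'}$ is the vertex $x_{v'}$ or an edge containing it. One edge of the truncated cube leaves $x$ in the direction $-\mathbf{u}_v$. Each edge $\sigma_{v'}$ gives another, in the direction $\pm(\mathbf{u}_{v'}-\mathbf{u}_v)$. The sign is $+$ for the edge pointing towards $\xi$, and $-$ for the $q_{v'}$ other edges.

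After a translation by $\cG$, the point $x$ lies in $\A$ and the group $N$ preserves $B_\xi$. Filter $D_x$ as in Lemma \ref{lem local}. The graded complex attached to $f$ is spanned by the truncated cubes along all of whose edges at $x$ the function $f$ decreases. It is zero if $m_v<0$. If $m_v>0$, it is the shift by one of
\[
\bigotimes_{v'\neq v}\big(\kappa^{r_{v'}}\longrightarrow\kappa\big),
\]
where each factor sits in degrees $1$ and $0$. Here $r_{v'}=1$ if $\varepsilon_{v'}m_{v'}<\varepsilon_vm_v$, and $r_{v'}=q_{v'}$ otherwise. Each map $\kappa^{r_{v'}}\to\kappa$ is onto. So the graded complex has homology only in degree $s$, and the same holds for $D_x$.
\end{proof}

\section{Examples}\label{sec examples}

\begin{example}
Let $\OS=\mathbb{F}_q[t,t^{-1},(t-1)^{-1}]$ and $\Gamma=\SL_2(\OS)$, so that $d=3$. By \cite[\S3.7]{SerreCohomology}, the number $\chi(\Gamma)$ is the value at $-1$ of the zeta function of $\OS$, namely $(1-q)/(1+q)$. Let $I$ be a prime ideal with $|I|=Q$, and let $G=\Gamma(I)$, which has index $Q^3-Q$. Theorem \ref{thm relative} gives
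\[
\dim H_3(G\bmod G_\sigma,\Fp)=\frac{q-1}{q+1}\,Q^3+O\Big(\frac{Q^3}{\log Q}\Big).
\]
The relative homology groups in degrees $1$ and $2$ have dimension $O(Q^3/\log Q)$.
\end{example}

\begin{example}
Let $\bG$ be the norm one group of a central division algebra of degree $r$ over $k$ that splits at $v$, and let $\cS=\{v\}$. For $|I|$ large, $X_I=\Gamma(I)\backslash X$ is a finite complex of dimension $r-1$, covered by the building of $\SL_r(k_v)$. Lattices of this kind are the source of the Ramanujan complexes of \cite{LSV}. The number $\nu$ of vertices of $X_I$ is proportional to $[\Gamma:\Gamma(I)]$, so it is bounded by a fixed power of $|I|$. Hence
\[
\dim H_i(X_I,\Fp)=O(\nu/\log\nu)\qquad\text{for all } i<r-1.
\]
By the universal coefficient theorem, the top-dimensional cycles modul $p$ that lift to $\mathbb{Z}$ form a subspace of codimension $O(\nu/\log\nu)$.
\end{example}

\begin{example}
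Let $\Lambda$ be a torsion-free cocompact lattice in $\SL_r(K)$, with $K$ a local field of characteristic $p$. Let $W$ be a homogeneous polynomial representation of $\mathrm{GL}_r$ whose degree $a$ is prime to $r$, for instance $K^r$. Suppose that a weight $(\mu_1,\dots,\mu_r)$, restricted to $\SL_r$, lies in the span of fewer than $r-1$ roots. Then $\sum_{j\in P}\mu_j=a\,\#P/r$ for some non-empty proper subset $P\subset\{1,\dots,r\}$, which is impossible. By Theorem \ref{thm vanishing}, the group $H^i(\Lambda,W)$ vanishes for $i\neq r-1$, and
\[
\dim_KH^{r-1}(\Lambda,W)=|\chi(\Lambda)|\dim W.
\]
\end{example}

\end{document}
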